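\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bC}{\mathbf C}
\newcommand{\bB}{\mathbf B}
\newcommand{\bp}{\mathbf p}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Capillary minimal graphs over a half-space]{Superlinear growth and non-affine examples for capillary minimal graphs over a half-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
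We prove two theorems on minimal graphs over $\R^n_+$ with constant contact angle $\theta\in(0,\pi)$. First, for all $n$ and $\theta$, a non-affine graph grows at least like $R^{1+\delta}$, both upwards and downwards, with $\delta=\delta(n,\theta)>0$. Second, non-affine graphs exist for every $\theta$ and every $n\ge8$. The construction rests on an explicit subcalibration, which shows that a singular capillary cone in $\R^8_+$ is minimizing for every angle, as conjectured by Firester, Tsiamis and Wang.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Write $\R^n_+=\{x_1>0\}$ and $B_R^+=B_R\cap\R^n_+$, and fix $\theta\in(0,\pi)$. The graph of $u\in C^\infty(\overline{\R^n_+})$ is a \emph{capillary minimal graph} if
\begin{equation}\label{eq:main}
\dv\frac{Du}{\sqrt{1+|Du|^2}}=0\quad\text{in }\R^n_+,\qquad
\frac{-u_1}{\sqrt{1+|Du|^2}}=\cos\theta\quad\text{on }\p\R^n_+ .
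\end{equation}
We ask how much growth a Liouville-type theorem for \eqref{eq:main} can allow, and in which dimensions a growth assumption is needed at all.

Wang--Wei--Zhang \cite{WWZ} showed that solutions of linear growth are affine if $n\le3$, or if $\cos^2\theta<\frac{(3n-7)(n-1)}{4(n-2)^2}$, or if they lie on one side of a linear function of small slope. They also showed that one-sided bounded solutions are affine. Wang--Wei--Xia--Zhang \cite{WWXZ} then proved, for general anisotropic integrands, that one-sided linear growth suffices for all $n$ and $\theta$. Without boundary, Ecker--Huisken \cite{EH} allow superlinear growth, and Yang \cite{Ya} found a polynomial growth gap for the gradient of anisotropic minimal graphs over $\R^n$.

Edelen--Li--Zhu \cite{ELZ} proved that no growth assumption is needed if $n\le k_*(\theta)$, the least dimension of a singular minimizing capillary cone. Wang--Zhang \cite{WZ}, improving on Chodosh--Edelen--Li \cite{CEL}, showed that $k_*\ge5$ always, that $k_*\ge6$ if $|\theta-90^\circ|<16.664^\circ$, and that $k_*\ge7$ if $|\theta-90^\circ|<4.580^\circ$. Also $k_*\ge7$ for $\theta$ near $0$ or $\pi$, by \cite{CEL} and the classification of one-phase cones in the preprint \cite{OA}.

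Less is known in the opposite direction. Firester--Tsiamis--Wang \cite{FTW} constructed singular capillary cones and proved $k_*\le7$ for $\theta$ near $0$, $\frac\pi2$ or $\pi$. They conjectured that their cone $\bC_{7,2,\theta}$ is minimizing for every angle. For $\theta=\frac\pi2$, half of the Bombieri--De Giorgi--Giusti graph \cite{BDG} is a non-affine solution over $\R^8_+$. Examples for other angles are anticipated in \cite[Remark 0.2]{ELZ}, but to our knowledge none was known in any dimension. Our results are the following.

\begin{theorem}[Liouville-type theorem]\label{thm:A}
For every $n\ge2$ and $\theta\in(0,\pi)$ there is $\delta=\delta(n,\theta)>0$ such that every non-affine solution of \eqref{eq:main} satisfies
\[
\sup_{B_R^+}u\ge cR^{1+\delta}\quad\text{and}\quad\inf_{B_R^+}u\le-cR^{1+\delta}
\]
for some $c>0$ and all large $R$. In particular, a solution whose positive part or negative part is $o(|x|^{1+\delta})$ is affine.
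\end{theorem}

\begin{theorem}[Non-affine graphs]\label{thm:B}
For every $n\ge8$ and every $\theta\in(0,\pi)\setminus\{\frac\pi2\}$, problem \eqref{eq:main} has a non-affine solution with $|Du(x)|\le C(1+|x|^2)$.
\end{theorem}

\begin{theorem}[Minimizing cones]\label{thm:C}
For every $\theta\in(0,\frac\pi2)$ there is a non-flat, $O(5)\times O(2)$-invariant capillary cone in $\R^8_+$ with angle $\theta$ that is strictly stable and minimizing. Hence $k_*(\theta)\le7$ for all $\theta\in(0,\pi)$.
\end{theorem}

Our cone is graphical over $\p\R^8_+$, so it is $\bC_{7,2,\theta}$ by the uniqueness statement in \cite{FTW}. Combining Theorem \ref{thm:B} with the results quoted above gives:

\begin{corollary}
If $|\theta-90^\circ|<4.580^\circ$, or if $\theta$ is close enough to $0$ or $\pi$, then all solutions of \eqref{eq:main} are affine if and only if $n\le7$.
\end{corollary}

\begin{remark}
One expects this equivalence for every $\theta$. We prove the ``only if'' half for every $\theta$. The ``if'' half remains open for $n=6,7$ outside the ranges of angles listed above. Our $\delta$ is not explicit; Theorem \ref{thm:B} shows that it cannot exceed $2$ when $n\ge8$ and $\theta\ne\frac\pi2$.
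\end{remark}

Let us describe the proofs. Theorem \ref{thm:C} uses a subcalibration in the sense of De Philippis--Paolini \cite{DP}. In the spirit of Lawlor \cite{La}, we build it on a family of planar slices. The slices are chosen so that one of them lies in the supporting hyperplane, which makes the boundary condition exact. The cone is not explicit, but it enters the construction only through the three bounds in \eqref{eq:bounds}, and these hold for all angles. What remains is a pair of elementary inequalities.

For Theorem \ref{thm:B}, no symmetry exchanges the two sides of the cone, so the barriers of \cite{BDG} are not available. We follow instead the idea of Simon \cite{Si} of tracking, across scales, a Jacobi field on the cylinder over the cone that is linear in the vertical variable. Our non-concentration estimate is of the kind used by Edelen--Sz\'ekelyhidi \cite{ES}. The weak Harnack inequality of Bombieri--Giusti \cite{BG} turns this into a gradient estimate. The same inequality gives Theorem \ref{thm:A}, through a decay argument related to \cite{Ya}.

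\medskip\noindent\emph{Organization.} Section \ref{sec:2} collects known facts on minimizers. Section \ref{sec:3} proves Theorem \ref{thm:C}. Section \ref{sec:4} constructs a minimizer in $\R^9_+$ with a gradient estimate. Section \ref{sec:5} proves Theorems \ref{thm:A} and \ref{thm:B}.

\section{Preliminaries}\label{sec:2}

\subsection{Notation}
We call $\{x_1=0\}$ the \emph{wall}, and write $\bB_R(\bp)$ for balls in $\R^{n+1}$. A set $F\subset\R^{n+1}_+$ of locally finite perimeter is a \emph{minimizer} if it minimizes
\[
J(F)=\mathcal H^n(\p^*F\cap\R^{n+1}_+)-\cos\theta\,\mathcal H^n(\p^*F\cap\p\R^{n+1}_+)
\]
under compactly supported changes, which may reach the wall. Inclusions between sets are understood up to null sets. We write $M$ for the closure of $\p^*F\cap\R^{n+1}_+$, $\nu$ for the outer normal of $F$, $A=d\nu$, and $\mu$ for the outer conormal along the wall. We call $F$ \emph{monotone} if $F-he_{n+1}\subset F$ for all $h>0$. Passing to the complement, or from $u$ to $-u$, replaces $\theta$ by $\pi-\theta$.

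\subsection{Capillary minimizers}
We use the following facts.
\begin{itemize}
\item[(M1)] \cite{DM,CEL} Both $F$ and its complement have volume at least $cR^{n+1}$ in balls $\bB_R$ centred on $M$, and $M$ has area comparable to $R^n$ there. Sequences of minimizers subconverge to minimizers, in $L^1_{\rm loc}$ and with local Hausdorff convergence of the sets $M$. Near regular points of the limit the convergence is smooth and one-sheeted, up to the wall. The singular set has dimension at most $n-4$.
\item[(M2)] \cite{ELZ} Blow-ups at wall points and blow-downs of minimizers are cones. The subgraph of a solution of \eqref{eq:main} is a minimizer. If $F$ is a monotone minimizer with $M\neq\emptyset$, then either $M$ is a half-plane, or every blow-down is non-planar and invariant under vertical translations. A minimizing cone with $M\neq\emptyset$ and $A=0$ on $\reg M$ is planar.
\item[(M3)] A minimizer cannot touch from the inside a smooth \emph{strict barrier}, that is, a hypersurface with positive mean curvature and with $\nu_1>\cos\theta$ on the wall. Otherwise, cutting $F$ along a slightly displaced barrier would lower $J$, by the divergence theorem applied to the normal field of the displaced barriers. This uses only competitors obtained by removing a piece near the contact point. The symmetric statement holds for the complement.
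\end{itemize}

A \emph{Jacobi field} is a solution of $\Delta w+|A|^2w=0$ with $\p_\mu w=\cot\theta\,A(\mu,\mu)w$ on the wall. The functions $\nu_i$, $i\ge2$, are Jacobi fields. The function $g=1-\cos\theta\,\nu_1$ satisfies the same boundary condition and $\Delta g+|A|^2g=|A|^2$. Hence $f=\nu_{n+1}/g$ satisfies
\begin{equation}\label{eq:f}
\dv(g^2\nabla f)=-g|A|^2f\quad\text{on }\reg M,\qquad\p_\mu f=0 .
\end{equation}
On a graph, $1/f$ is the capillary area element used in \cite{WWZ}.

\begin{lemma}[Weak Harnack inequality]\label{lem:WH}
There are $L>1$ and $C$, depending on $n,\theta$, with the following property. Let $F$ be a minimizer in $\R^{n+1}_+$ and let $\bp\in M$ lie on the wall. If $h\ge0$ is smooth and bounded on $\reg M\cap\bB_{LR}(\bp)$, with $\dv(g^2\nabla h)\le0$ and $\p_\mu h=0$, then
\[
R^{-n}\int_{M\cap\bB_R(\bp)}h\le C\inf_{\reg M\cap\bB_R(\bp)}h .
\]
\end{lemma}

\begin{proof}
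By \cite[Section 2]{ELZ}, there is $\varsigma=\varsigma(n,\theta)>0$ such that minimizers in $\bB_1$ satisfy
\[
\min_{k\in\R}\|h-k\|_{L^{n/(n-1)}(M\cap\bB_\varsigma)}\le\varsigma^{-1}\|\nabla h\|_{L^1(M\cap\bB_1)} .
\]
The Sobolev inequality holds for functions that need not vanish on the wall \cite[Section 2]{WZ}. The weight $g^2$ is bounded above and below, the Neumann condition removes all boundary terms, and the singular set has zero capacity by (M1). So the iteration of Bombieri--Giusti \cite{BG} for supersolutions applies unchanged.
\end{proof}

\section{Minimizing capillary cones}\label{sec:3}

Let $\theta\in(0,\frac\pi2)$. Apart from $\bC,\Sigma,E,X,\gamma,\psi,\psi_1,\Lambda_1$, the symbols of this section are local to it.

\subsection{The cones}
Write $x=(x_1,x',x'')\in\R_+\times\R^5\times\R^2$, $r=|x'|$ and $(x_1,|x''|)=(w\cos\alpha,w\sin\alpha)$ with $0\le\alpha\le\frac\pi2$. Let $e_r,e_w,e_\alpha$ be the corresponding unit vectors. For a function $\vt(\alpha)$ put
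\[
\tau=\tan\vt,\qquad E=\{w<r\tau(\alpha)\},\qquad\bC=\{w=r\tau(\alpha)\},\qquad\Sigma=\bC\cap\mathbb S^7 .
\]
The outer normal is $\nu=\cos\phi\,(\cos\vt\,e_w-\sin\vt\,e_r)-\sin\phi\,e_\alpha$, where $\phi$ is defined by the first equation below. The second equation says that $\bC$ is minimal:
\begin{equation}\label{eq:ode}
\vt_\alpha=\sin\vt\tan\phi,\qquad\phi_\alpha+\cot\alpha\tan\phi=(2-4\tau^2)\cos\vt .
\end{equation}
On the wall $e_\alpha=-e_1$, so the contact angle is $\frac\pi2-\phi(\frac\pi2)$.

A prime denotes the arclength derivative $\frac{\cos\phi}{\sin\vt}\p_\alpha$ along the profile curve of $\Sigma$. On $\Sigma$ set
\[
k=\tau\cos\phi,\quad p=\tau\sin\phi=-\frac{r'}r,\quad q=\frac{|x''|'}{|x''|}=\frac{\sin\phi}\tau+\frac{\cot\alpha\cos\phi}{\sin\vt},
\]
\[
m=\frac{\cot\alpha\tan\phi}{\cos\vt},\qquad\chi=\frac{1-m}{\tau^2},\qquad\xi=2-\chi,\qquad\lambda=\frac{\xi q}{\chi p}.
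\]
The principal curvatures of $\Sigma$ are $-k$ (four times), $\chi k$ and $(2+\xi)k$. From the definitions,
\begin{equation}\label{eq:alg}
pq+\chi k^2=1,\qquad q=\chi p+m/p .
\end{equation}
Equation \eqref{eq:ode} and the Codazzi equation $(\chi k)'=2\xi kq$ give
\begin{equation}\label{eq:kpxi}
k'=(3+\xi)pk,\qquad p'=p(p+q)-2\xi k^2,\qquad\xi'=\chi(3+\xi)p-2\xi q .
\end{equation}
Using \eqref{eq:alg} and $\xi q=\chi\lambda p$, we deduce
\begin{gather}
(\chi k^2)'=(3+\xi+2\lambda)\chi k^2p,\qquad\frac{q'}q=-p-q-(3+\xi)\frac{\chi k^2}q,\label{eq:q}\\
\frac{\lambda'}\lambda=\Big(\frac{3+\xi}\lambda-4\Big)q+(1+\xi-2\lambda)p-(3+\xi-2\lambda)\frac{\chi k^2}q.\label{eq:lambda}
\end{gather}

\begin{lemma}\label{lem:exist}
There is a solution of \eqref{eq:ode} on $[0,\frac\pi2]$ with $\phi(0)=0$ and $\phi(\frac\pi2)=\frac\pi2-\theta$, such that $0<\phi<\frac\pi2$, $0<\tau<1$ and $0<\xi<\lambda<1$ on $(0,\frac\pi2)$. Moreover $\lambda(0+)=\frac34$ and $\lambda(\frac\pi2)=\xi(\frac\pi2)$.
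\end{lemma}

\begin{proof}
For $\tau_0\in(0,1/\sqrt2)$ take the solution that is regular at the axis $\alpha=0$ and has $\tau(0)=\tau_0$. Then $\phi=(1-2\tau_0^2)\cos\vt(0)\,\alpha+O(\alpha^3)$, so $\xi(0)=0$. The last equation in \eqref{eq:kpxi} gives $\lambda(0+)=\frac34$.

Let $(0,\alpha_1)\subset(0,\frac\pi2)$ be the maximal interval on which $p>0$, $\xi>0$ and $0<\lambda<1$. There $m>0$, so $\xi<\lambda$ by \eqref{eq:alg}. Hence $\chi>1$ and $\tau<1$. Since $k$ increases, $\tau\ge\tau_0$ and $\cos\phi\ge\tau_0$, so the solution extends to $\alpha_1$.

Suppose $\alpha_1<\frac\pi2$, so that $q(\alpha_1)>0$. If $p(\alpha_1)=0$, then $\xi q\le\chi p$ forces $\xi(\alpha_1)=0$. Thus $\phi=0$ and $\tau^2=\frac12$ at $\alpha_1$, and the solution is constant, which is false. If $p(\alpha_1)>0$, then $\xi$ cannot reach $0$, since there $\xi'=6p>0$. Nor can $\lambda$ reach $1$, since there $\lambda'<0$ by \eqref{eq:lambda}. So $\alpha_1=\frac\pi2$.

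The value $\phi(\frac\pi2)$ is continuous in $\tau_0$ and tends to $0$ as $\tau_0\to1/\sqrt2$. From $k'/k\le-4r'/r$ and $r^2\ge\frac12$ we get $k\le4\tau_0$. At the wall $m=0$, so $\tau^2=1/\chi\ge\frac12$. Hence $\phi(\frac\pi2)\to\frac\pi2$ as $\tau_0\to0$, and every value in $(0,\frac\pi2)$ is attained. Finally, $m=0$ gives $\lambda=\xi$ at the wall.
\end{proof}

Fix this solution and put
\begin{equation}\label{eq:Lambda}
S=\sin^2\vt,\qquad\eta=(\lambda-\xi)p,\qquad b=\eta p,\qquad\Lambda=4(1+\tau^2)+\eta'+(q+2\xi p)\eta+\eta^2 .
\end{equation}
Note that $\eta$ vanishes at the axis and at the wall.

\begin{lemma}\label{lem:bounds}
We have $\Lambda(0)<6$ and
\begin{equation}\label{eq:bounds}
S\le\tfrac12,\qquad\eta^2\le b\le\tfrac15,\qquad\Lambda\le6 .
\end{equation}
\end{lemma}

\begin{proof}
The bounds $S\le\frac12$ and $\eta^2\le b$ follow from Lemma \ref{lem:exist}. Since $pq\le1$, we have $p^2\le p/q=\xi/(\chi\lambda)$. Hence $b\le\xi(1-\xi)/(2-\xi)\le\frac15$.

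By \eqref{eq:kpxi} and \eqref{eq:lambda},
\[
\eta'=(3+2\xi-3\lambda)pq+(\xi^2+\lambda\xi+2\lambda-2\lambda^2-6)p^2+(\xi^2-3\xi)k^2 .
\]
Insert this in \eqref{eq:Lambda} and use $\tau^2=k^2+p^2$, $\xi q=\chi\lambda p$ and $pq+\chi k^2=1$. The result is
\begin{equation}\label{eq:6L}
6-\Lambda=(2\lambda-1)pq+(2-4\lambda+\lambda^2)p^2+\xi(1-\xi)k^2 .
\end{equation}
At the axis this equals $\frac12(1-2\tau_0^2)>0$.

\textbf{Case 1: $\lambda\ge\frac12$.} Here $q/p=\chi\lambda/\xi\ge2-\lambda$, so $6-\Lambda\ge\lambda(1-\lambda)p^2\ge0$.

\textbf{Case 2: $\lambda<\frac12$.} Consider
\[
T=\frac{\chi k^2}{q^2}\cdot\frac{\lambda(1-\lambda)}{1-2\lambda},
\]
which tends to $+\infty$ at the left end of each component of $\{\lambda<\frac12\}$. At a point where $T=1$, equation \eqref{eq:lambda} gives
\[
\frac{\lambda'}\lambda\ge\frac{\chi k^2}q\Big[\frac{(1-\lambda)(3+\xi-4\lambda)}{1-2\lambda}-(3+\xi-2\lambda)\Big]=\frac{\chi k^2}q\cdot\frac{\lambda(1+\xi)}{1-2\lambda}>0 .
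\]
Also $\chi k^2/q^2$ increases, by \eqref{eq:q}. So $T'>0$ at such a point, and therefore $T>1$ throughout. It follows that
\[
\xi(1-\xi)k^2\ge\xi(1-\lambda)k^2=T(1-2\lambda)pq\ge(1-2\lambda)pq .
\]
The middle term of \eqref{eq:6L} is nonnegative, so $\Lambda\le6$.
\end{proof}

Let $\psi_1>0$ be the first eigenfunction on $\Sigma$ for the Jacobi boundary condition, with $(\Delta_\Sigma+|A|^2)\psi_1=\Lambda_1\psi_1$.

\begin{lemma}\label{lem:spec}
We have $4<\Lambda_1<6$. Every other $O(5)\times O(2)$-invariant eigenfunction of $-(\Delta_\Sigma+|A|^2)$ has a positive eigenvalue.
\end{lemma}

\begin{proof}
The components of $\nu$ along $x'$ are Jacobi fields. So $a=kr=-\nu\cdot e_r$ satisfies the boundary condition and $(\Delta_\Sigma+|A|^2)a=4(1+\tau^2)a$. On invariant functions $\Delta_\Sigma h=h''+(q-4p)h'$, and $a'=(2+\xi)pa$. Hence $\tilde a=a\exp\int\eta$ satisfies $(\Delta_\Sigma+|A|^2)\tilde a=\Lambda\tilde a$. It also satisfies the boundary condition, because $\eta=0$ at the wall. Integrating both equations against $\psi_1$ gives $4<\Lambda_1<6$.

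Any other invariant eigenfunction has a nodal domain $\{\alpha<\alpha_1\}$ with $\alpha_1<\frac\pi2$. On its closure, $\nu_1=\cos\phi\cos\vt\cos\alpha+\sin\phi\sin\alpha$ is a positive solution of $(\Delta_\Sigma+|A|^2)\nu_1=0$. So the eigenvalue is positive.
\end{proof}

Define $\gamma\in(1,2)$ by $\gamma(5-\gamma)=\Lambda_1$. Then $\psi=|x|^{-\gamma}\psi_1$ is a positive Jacobi field on $\bC$.

\subsection{The subcalibration}

\begin{proposition}\label{prop:cal}
There is a $0$-homogeneous vector field $X$ on $\overline{\R^8_+}$, locally Lipschitz off $\{r=0\}\cup\{w=0\}$, such that $|X|\le1$, $X=\nu$ on $\bC$, $X\cdot e_1=\cos\theta$ on the wall, and
\[
\dv X\le-c\,\frac{\dist(x,\bC)}{|x|^2}\ \text{ in }E,\qquad\dv X\ge c\,\frac{\dist(x,\bC)}{|x|^2}\ \text{ outside }E .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1. The ansatz.} Let $y=w/(r\tau(\alpha))$, so that $E=\{y<1\}$. Put $\bar b=(1-S)b$ and
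\[
P=\eta\sin\vt\cos\vt\cos^2\phi=\eta k^2r^2/\tau,
\]
where the last expression is evaluated on $\Sigma$. For functions $\kappa(y)$, $G(y)$, $H(y,\alpha)$ vanishing at $y=1$, define
\[
X=\cos\phi\,(U\cos\vt\,e_w-V\sin\vt\,e_r)+(P\kappa-\sin\phi)e_\alpha,
\]
\[
U=1+\bar b\kappa-S(G+H),\qquad V=1+\bar b\kappa+(1-S)G .
\]
Then $X=\nu$ on $\bC$. On the wall $P=0$, so $X\cdot e_1=\cos\theta$. From $P\sin\phi=\bar b\cos^2\phi$ and $\bar b^2=S(1-S)\eta^2\sin^2\phi$ we find $|X|^2=1+S(1-S)\cos^2\phi\cdot N$, where
\begin{equation}\label{eq:N}
N=\eta^2\kappa^2+G^2+S(2GH+H^2)-2(1+\bar b\kappa)H .
\end{equation}

In the variables $(y,\alpha)$,
\[
w\dv X=2X_w+y\p_yX_w+\tau y(4X_r-y\p_yX_r)+\frac{\p_\alpha(X_\alpha\sin\alpha)}{\sin\alpha}-\frac{\tan\phi}{\cos\vt}\,y\p_yX_\alpha .
\]
We have $(\log\sin\alpha)'=q-p/\tau^2$ and $\tau'/\tau=p(1+\tau^{-2})$. With \eqref{eq:kpxi} and \eqref{eq:Lambda}, this gives
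\[
\frac{\p_\alpha(P\sin\alpha)}{\sin\alpha}=S\cos\vt\cos\phi\,\Big[\Lambda-\eta^2-4(1+\tau^2)+b\Big(3-\frac2{\tau^2}\Big)\Big].
\]
Also $P\tan\phi/\cos\vt=b\cos\vt\cos\phi$. Using \eqref{eq:ode} we obtain $w\dv X=S\cos\vt\cos\phi\cdot I$, where
\begin{equation}\label{eq:I}
\begin{split}
I={}&-y\big[(1-y)G_y+H_y\big]-(2+4y)G-2H+4(1+\tau^2)(1-y-\kappa)\\
&+(\Lambda-\eta^2)\kappa+b\big[(3-4y)\kappa-y(1-y)\kappa_y\big].
\end{split}
\end{equation}

\textbf{Step 2. The side $y<1$.} With $t=1-y\in[0,1]$, choose
\[
\kappa=t,\qquad G=2.8t-2.4t^2,\qquad H=H_0+\tfrac12\eta^2t^2,\qquad H_0=3.95t^2-t^3 .
\]
Then \eqref{eq:I} and \eqref{eq:bounds} give
\[
I=-0.1t-0.8t^2+0.2t^3+(\Lambda-6)t+(3b-2\eta^2)t^2\le-0.1t .
\]
Next,
\[
N=\big[G^2+S(2GH_0+H_0^2)-2H_0\big]+\big[S\eta^2t^2\big(G+\tfrac12(H+H_0)\big)-2\bar btH\big].
\]
The second bracket is nonpositive, since $S\eta^2\le\bar b$ and $tG\le H_0\le H$. Since $S\le\frac12$, the first bracket is at most
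\[
G^2+GH_0+\tfrac12H_0^2-2H_0=t^2\big(-0.06-0.38t+1.28125t^2-1.55t^3+0.5t^4\big).
\]
This is nonpositive, because $1.28125t-1.55t^2+0.5t^3\le1.28125t-1.05t^2<0.4$.

\textbf{Step 3. The side $y>1$.} With $t=1-1/y\in[0,1)$, choose
\[
\kappa=-t,\qquad G=-\tfrac52t,\qquad H=Kt^2\big(1+\tfrac54\bar bt\big),\qquad K=\tfrac12\big(\tfrac{25}4+\eta^2\big)\le\tfrac{13}4 .
\]
Since $\bar b\le\frac15$, we have $(1-\bar bt)H\ge Kt^2$ and $0\le H\le5t=-2G$. Hence $N\le0$. Using $y=1+yt$ in \eqref{eq:I}, we get
\[
I=\big(\tfrac{25}4-\Lambda\big)t+(6-4\tau^2+4b)yt^2-\tfrac54K\bar b(3t^2-t^3)\ge\tfrac14t+(2-9b)t^2\ge\tfrac14t .
\]
On both sides $t\ge c\dist(x,\bC)/|x|$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The field $X$ is bounded, and its exceptional set has codimension at least $3$. So the divergence theorem gives, for every $D$ with $D\triangle E$ bounded,
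\begin{equation}\label{eq:cal}
J(D)-J(E)\ge\int_{D\triangle E}|\dv X|\ge c\int_{D\triangle E}\frac{\dist(x,\bC)}{|x|^2}.
\end{equation}
The cone is non-flat since $k>0$, and strictly stable since $\Lambda_1<\frac{25}4$. Complements give the angles above $\frac\pi2$, and half of the Simons cone gives $\theta=\frac\pi2$.
\end{proof}

\section{Gradient estimates}\label{sec:4}

We keep $\theta\in(0,\frac\pi2)$ and work in $\R^9_+\ni(x,z)$. Put $\rho=|x|$, $Q_R(z_0)=B_R^+\times(z_0-R,z_0+R)$ and $Q_R=Q_R(0)$. A set is \emph{admissible} in a cylinder if it is monotone, $O(5)\times O(2)$-invariant and minimizing there. Fix $\beta=\frac{11}4$. Then $\frac52<\beta<5-\gamma$ and $\beta(5-\beta)>\Lambda_1$.

The field $Z=(\nu-\cos\theta\,e_1)/g$ on $\bC$ satisfies $Z\cdot\nu=1$ and is tangent to the wall along $\p\bC$. So $(\zeta,s)\mapsto\zeta+sZ(\zeta)$ parametrizes a conical neighbourhood of $\bC$ in $\overline{\R^8_+}$. Extend $s$ to a continuous, invariant, $1$-homogeneous function with $E=\{s<0\}$ and $\bC=\{s=0\}$. Regard $\psi$ as a function of $\zeta$ near $\bC$, and extend it to a positive, continuous, invariant function of degree $-\gamma$.

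Near $\bC\times\R$, capillary minimal hypersurfaces are graphs $s=v(\zeta,z)$. They solve a quasilinear oblique derivative problem whose linearization is the Jacobi problem on $\bC\times\R$. By (M1) and Schauder estimates, minimizers converging to $E\times\R$ are such graphs away from the axis $\{\rho=0\}$. After division by a bound for their size, these graphs subconverge smoothly to a Jacobi field. We set
\[
\|F\|=\operatorname{ess\,sup}\big\{|s|\rho^\beta:(x,z)\in(F\triangle(E\times\R))\cap Q_1\big\}.
\]
We say that $F$ is \emph{within $h$ of $v$} in $Q$ if $\{s<v-h\}\cap Q\subset F\cap Q\subset\{s<v+h\}$.

\subsection{Linear approximation}

\begin{lemma}[Non-concentration]\label{lem:NC}
For every $\kappa>0$ there is $\rho_0>0$ such that, if $F$ is admissible in $Q_1$ and $\|F\|\le m$, then $|s|\rho^\beta\le\kappa m$ on $(F\triangle(E\times\R))\cap\{\rho\le\rho_0,\ |z|\le\frac12\}$.
\end{lemma}

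\begin{proof}
Otherwise there are counterexamples with bad points $(x_j,z_j)$, $x_j\to0$. Translate $z_j$ to $0$ and dilate by $|x_j|^{-1}$. We get sets $F_j$, admissible in cylinders that exhaust $\R^9_+$, and numbers $m_j>0$. On $F_j\triangle(E\times\R)$ we have $|s|\le m_j\rho^{-\beta}$, while $|s|\ge\kappa m_j$ at some point of it with $\rho=1$, $z=0$. Since $|s|\le C\rho$, we may assume that $m_j$ converges.

\textbf{Case 1: $m_j\to0$.} The graphs divided by $m_j$ converge to a Jacobi field $v\not\equiv0$, monotone in $z$, with $|v|\le C\rho^{-\beta}$. Its limits as $z\to\pm\infty$ are Jacobi fields on $\bC$ with the same bound. They vanish, by comparison with $\ep(\rho^{-\gamma}+\rho^{\gamma-5})\psi_1$ for every $\ep>0$. Hence $v=0$, a contradiction.

\textbf{Case 2: $\lim m_j>0$.} By (M1), $F_j$ subconverges to a monotone minimizer different from $E\times\R$. One of its limits as $z\to\pm\infty$ is then $D\times\R$, where $D\ne E$ is a minimizer in $\R^8_+$ and $|s|\le C\rho^{-\beta}$ on $D\triangle E$. For large $\rho$ the boundary of $D$ is a graph $v$ with $|v|+\rho|\nabla v|\le C\rho^{-\beta}$.

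Let $\chi$ be a cut-off equal to $1$ on $B_R$ and $0$ outside $B_{2R}$. Let $D_R$ be $D$ with $v$ replaced by $\chi v$. Let $E_R$ equal $E$ in $B_R$ and be bounded by the graph of $(1-\chi)v$ outside. By \eqref{eq:cal} and the minimality of $D$,
\[
\int_{(D\triangle E)\cap B_{R/2}}|\dv X|\le J(D_R)-J(E)+J(E_R)-J(D).
\]
On the right only the annulus contributes, and the terms linear in $v$ cancel. So the right side is $O(R^{5-2\beta})\to0$. Hence $D=E$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:LA}
There is $C_1$ such that for every $\kappa>0$ the following holds when $m$ is small enough. If $F$ is admissible in $Q_1$ and $\|F\|\le m$, then $F$ is within $m(C_1+\kappa\rho^{-\beta})$ of $a(z)\psi$ in $Q_{1/2}$, for some $a$ with $\|a\|_{C^2[-1/2,1/2]}\le C_1m$.
\end{lemma}

\begin{proof}
Near the axis the claim follows from Lemma \ref{lem:NC} and $\gamma<\beta$. By compactness it therefore suffices to show the following: an invariant Jacobi field $v$ in $Q_1$ with $|v|\le C\rho^{-\beta}$ satisfies $|v-a(z)\psi|\le C$ in $Q_{1/2}$, with $\|a\|_{C^2}\le C$.

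Put $\Delta_N=\p_\rho^2+\frac{N-1}\rho\p_\rho+\p_z^2$. A subsolution of $\Delta_N$ bounded by $C\rho^{-b}$, with $0<b<N-2$ and $b\ne2$, is locally bounded by $C(1+\rho^{2-b})$. To see this at height $z_0$, compare it with the supersolution
\[
C(z-z_0)^2\rho^{-b}+\frac{C'\rho^{2-b}}{b-2}+C''+\ep\rho^{2-N}
\]
and let $\ep\to0$. Repeating this argument, the subsolution is locally bounded.

Write $v=h(\rho,z)\psi+v^\perp$, with $v^\perp$ orthogonal to $\psi_1$ on each link. By Lemma \ref{lem:spec}, $\|v^\perp(\rho,\cdot,z)\|_{L^2(\Sigma)}$ is a subsolution of $\Delta_7$. Hence it is locally bounded, and so is the Jacobi field $v^\perp$.

Next, $\Delta_Nh=0$ with $N=7-2\gamma>3$, and $|h|\le C\rho^{\gamma-\beta}$ with $\beta-\gamma<N-2$. So $h$ is locally bounded. Then $\p_zh=O(\rho^{-1})$ solves the same equation, and it is locally bounded because $1<N-2$. The same holds for higher $z$-derivatives. Integrating $(\rho^{N-1}h_\rho)_\rho=-\rho^{N-1}h_{zz}$ gives $h=a(z)+O(\rho^2)$ with $\|a\|_{C^2}\le C$. Finally, $\rho^2\psi$ is bounded since $\gamma<2$.
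\end{proof}

\subsection{Iteration}
Given $\delta_0>0$, we call $F$ \emph{$\ep$-linear} if it is admissible in $Q_1$ and within $\delta_0\ep\rho^{-\beta}$ of $-\ep z\psi$ in $Q_1$. Such a set has $\|F\|\le C\ep$. When $\|F\|$ is small, put
\[
\omega(F)=\min\{\nu_9:\ (x,z)\in M,\ \rho=\tfrac12,\ |z|\le\tfrac12\}.
\]

\begin{proposition}\label{prop:step}
Fix $\delta_0$ small, depending on $\theta$. For every $\iota\in(0,\frac12)$ there are $\ell\in(0,\frac18)$ and $\ep_*>0$ such that the following holds for $F$ admissible in $Q_1$.
\begin{itemize}
\item[(i)] If $\|F\|\le\ep_*$, then $\|\ell^{-1}F\|\le\ell^{-1-\gamma-\iota}\|F\|$ and $\omega(\ell^{-1}F)\ge\ell^{-\gamma+\iota}\omega(F)$.
\item[(ii)] If $F$ is $\ep$-linear and $\ep\le\ep_*$, then $\ell^{-1}(F-z_0e_9)$ is $\ep'$-linear for some $|z_0|\le\frac1{16}$ and some $\ep'$ with $\ell^{-\gamma+\iota}\le\ep'/\ep\le\ell^{-\gamma-\iota}$.
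\end{itemize}
\end{proposition}

\begin{proof}
The constants $c,C$ below do not depend on $\ell$. We choose $\delta_0$, then $\ell$, then $\kappa$, then $\ep_*$.

(i) Lemma \ref{lem:LA} with $\kappa\le\ell^{\beta-\gamma}$ gives $\|\ell^{-1}F\|\le C\ell^{-1-\gamma}\|F\|$.

For the second claim we may assume $\omega(F)>0$. Along a sequence with $\|F\|\to0$, the Harnack inequality shows that $\nu_9/\omega(F)$ subconverges off the axis to a Jacobi field $w\ge0$, with $w\ge1$ on $\{\rho=\frac12,\ |z|\le\frac12\}$. On $Q_{1/2}$ compare $w$ with
\[
c\big(1+\tfrac83\rho^2-8z^2\big)\psi-\ep\rho^{-\beta}\psi_1 .
\]
This is a subsolution since $7-2\gamma\ge3$. It is negative near the axis and on $|z|=\frac12$. Letting $\ep\to0$ gives $w\ge c\psi/2$ for $|z|\le\frac14$. Hence $\omega(\ell^{-1}F)\ge c\ell^{-\gamma}\omega(F)$ when $\ep_*$ is small. For small $\ell$ the constants are absorbed in $\ell^{\pm\iota}$.

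(ii) Let $a$ be given by Lemma \ref{lem:LA}, with $m=C\ep$ and $\kappa\le\delta_0$. Comparing the two descriptions of $F$ at $\rho=\delta_0^{1/\beta}$ gives $|a+\ep z|\le C\ep\delta_0^{\gamma/\beta}$. Since $\|a\|_{C^2}\le C\ep$, interpolation gives $\|a+\ep z\|_{C^1}\le\ep/16$ if $\delta_0$ is small. So $a$ has a zero $z_0$ with $|z_0|\le\frac1{16}$.

Put $\ep'=-a'(z_0)\ell^{-\gamma}$, which lies between $\frac12\ep\ell^{-\gamma}$ and $2\ep\ell^{-\gamma}$. In $Q_1$, the set $\ell^{-1}(F-z_0e_9)$ is within
\[
C\ep\ell^{-\gamma}\big(\ell+\ell^{\gamma-1}+\kappa\ell^{\gamma-1-\beta}\big)\rho^{-\beta}
\]
of $-\ep'z\psi$. Since $\gamma>1$, this is at most $\delta_0\ep'\rho^{-\beta}$ when $\ell$, and then $\kappa$, are small.
\end{proof}

\begin{lemma}\label{lem:start}
There are $\ep$-linear sets with $\ep>0$ arbitrarily small.
\end{lemma}

\begin{proof}
\textbf{Step 1. A Dirichlet problem.} Let $T$ be large, let $t>0$ be small, and put $v_0=-t\tanh(z/T)\psi$. There is a set $F$, admissible in $B_1^+\times\R$, which equals $\{s<v_0\}$ for $\rho>1$ and minimizes under compact changes in the closed cylinder.

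To construct it, truncate the data between the two minimizing half-spaces $\{z+x_1\cot\theta<\pm K\}$. Intersection with the upper one, or union with the lower one, does not increase $J$, so minimizers exist and lie between them. Since $J$ is submodular, there is a largest minimizer. It is invariant, and comparison with its downward translates shows that it is monotone. Now let $K\to\infty$.

Let $m$ be the essential supremum of $|s|\rho^\beta$ on $F\triangle(E\times\R)$ in the whole cylinder. The slices of $F$ lie between their limits $D_\pm$ as $z\to\pm\infty$, which minimize in $\overline{B_1^+}$ with data $\{s<\mp t\psi\}$. Comparing $D_\pm$ with $E$ and using \eqref{eq:cal} gives
\[
\int_{(D_\pm\triangle E)\cap B_1}|\dv X|\le Ct .
\]
The volume density estimates then give $m\to0$ as $t\to0$. They also apply on $\rho=1$, at points away from $\bC$: there the data are locally empty or full, so the one-sided competitors needed for the estimate are allowed.

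\textbf{Step 2. Barriers.} Perturb $\psi_1$ slightly to get $\Phi=\rho^{-\beta}\tilde\psi_1>0$ with
\[
(\Delta+|A|^2)\Phi\le-c\rho^{-\beta-2},\qquad\p_\mu\Phi>\cot\theta\,A(\mu,\mu)\Phi .
\]
Take $\rho_0$ from Lemma \ref{lem:NC} with $\kappa=T^{-2}$, and decrease it so that $\rho_0^{\beta-\gamma}\le T^{-2}$. The Jacobi operator applied to $v_0$ is $O(tT^{-2})\psi$. So there is $\lambda_0=\lambda_0(T)>0$ such that, for small $t$, the graphs $s=v_0\pm\lambda\Phi$ are strict barriers on $\rho_0/2\le\rho\le2$ whenever $CtT^{-2}\le\lambda\le\lambda_0$.

For $\lambda=\lambda_0$ and small $t$, the interface of $F$ lies between these barriers. Now decrease $\lambda$. As long as $\lambda\ge C(m+t)T^{-2}$, Lemma \ref{lem:NC} excludes contact in $\rho\le\rho_0$. Contact in $\rho_0\le\rho\le1$ is excluded by (M3); on $\rho=1$ we use that the data lie strictly between the barriers. Contact at $z=\pm\infty$ is excluded by the same argument, applied to a limit of vertical translates.

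Thus $F$ is within $C(m+t)T^{-2}\rho^{-\beta}$ of $v_0$ in the whole cylinder, with $C$ independent of $T$. For large $T$ this gives $m\le Ct$. With $\ep=t/T$, the set $F$ is then within $C\ep T^{-1}\rho^{-\beta}$ of $-\ep z\psi$ in $Q_1$. Fix $T\ge C/\delta_0$ and let $t\to0$.
\end{proof}

\subsection{The global estimate}

\begin{theorem}\label{thm:grad}
There is a monotone minimizer $F\subset\R^9_+$, with $R_i^{-1}F\to E\times\R$ in $Q_{1/2}$ along some sequence $R_i\to\infty$, such that
\begin{equation}\label{eq:grad}
\nu_9\ge c\,\big(1+|x|+|z|^{1/3}\big)^{-2}\quad\text{on }\reg M .
\end{equation}
\end{theorem}

\begin{proof}
Put $\varpi=\frac{1+2\iota}{1+\gamma+\iota}$. Since $1<\gamma<2$, we can fix $\iota$ so small that
\begin{equation}\label{eq:iota}
\tfrac13<\varpi<1,\qquad6\iota+3\gamma\varpi\le2 .
\end{equation}

\textbf{Step 1. Construction of $F$.} Start from a set given by Lemma \ref{lem:start} and apply Proposition \ref{prop:step}(ii) repeatedly. The amplitude $\ep$ increases geometrically. Keep the last set whose amplitude is at most $\ep_*$. As the initial amplitude tends to $0$, the number of steps tends to infinity, and these sets subconverge to a set $F$ admissible in all of $\R^9_+$. With $R_i=\ell^{-i}$, there are $z_i$ and $\ep_i$ such that $R_i^{-1}(F-z_ie_9)$ is $\ep_i$-linear and
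\begin{equation}\label{eq:amp}
|z_i|\le R_i/8,\qquad cR_i^{-\gamma-\iota}\le\ep_i\le\ep_*R_i^{-\gamma+\iota}.
\end{equation}
In particular $R_i^{-1}F\to E\times\R$ in $Q_{1/2}$.

\textbf{Step 2. Descent to the scale of a given point.} Let $\bp=(x,z)\in\reg M$. Let $R=R_i$ be the smallest of the scales with $R\ge K(1+|\bp|)$, where $K$ is a large constant. Then $|z-z_i|\le R/4$. Write $F^r=r^{-1}(F-ze_9)$.

By $\ep_i$-linearity, $\|F^{R/2}\|\le C\ep_i$. Away from the axis, the rescaled graph function drops by at least $c\ep_i$ over a vertical interval of length one. So the Harnack inequality for $\nu_9$ gives $\omega(F^{R/2})\ge c\ep_i$. By Proposition \ref{prop:step}(i), for $r=\ell^jR/2$ we have
\begin{equation}\label{eq:descent}
\|F^r\|\le C\ep_i(R/r)^{1+\gamma+\iota},\qquad\omega(F^r)\ge c\ep_i(R/r)^{\gamma-\iota},
\end{equation}
as long as the first bound stays below $\ep_*$. By \eqref{eq:amp} this is the case for $r\ge K'R^\varpi$, with $K'$ a large constant. Take the smallest such $r$ with $r\ge|x|+K'R^\varpi$; it exists if $K$ is large.

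\textbf{Step 3. Conclusion.} By the Harnack inequality away from the axis, $\nu_9\ge c\,\omega(F^r)$ on a part of $M\cap Q_r(z)$ of area at least $cr^8$. Apply Lemma \ref{lem:WH} to $f=\nu_9/g$ in a ball of radius $3r$ centred at a wall point of $M$ in $\overline{Q_r(z)}$. This ball contains $\bp$, so \eqref{eq:amp} and \eqref{eq:descent} give
\[
\nu_9(\bp)^{-1}\le CR^{2\iota}r^\gamma\le CR^{2\iota}\big(|x|+R^\varpi\big)^\gamma .
\]
With $Y=1+|x|+|z|^{1/3}$ we have $R\le CY^3$. By \eqref{eq:iota}, the right side is at most $CY^{6\iota+3\gamma\varpi}\le CY^2$.
\end{proof}

\section{The Liouville-type theorem and non-affine graphs}\label{sec:5}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $u$ be non-affine, normalized by $u(0)=0$, and let $M$ be its graph. Put $m(R)=\inf_{M\cap\bB_R}f>0$, with $f$ as in \eqref{eq:f}.

\textbf{Step 1. Decay of $\nu_{n+1}$.} We claim that there is $\ep_0=\ep_0(n,\theta)>0$ such that $m(LR)\le(1-\ep_0)m(R)$ for all large $R$.

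If not, there are non-affine solutions $u_j$, each of which satisfies $m_j(LR)\ge(1-\frac1j)m_j(R)$ for arbitrarily large $R$. Choose such a radius $R_j$ for which $R_j^{-1}M_j$ is $\frac1j$-close in $\bB_j$ to a blow-down $\mathbf K_j$ of $M_j$. By (M2), $\mathbf K_j$ is a non-planar cone. A subsequence converges to a minimizing cone $\mathbf K$. This cone is non-planar, since otherwise (M1) would make $\mathbf K_j$ smooth at its vertex.

Apply Lemma \ref{lem:WH} to $f_j-m_j(LR_j)$. It shows that $f_j/m_j(LR_j)\to1$ in $L^1$ on $R_j^{-1}M_j\cap\bB_1$. Passing to the limit in \eqref{eq:f} on $\reg\mathbf K$ gives $A=0$ there, which contradicts (M2). This proves the claim.

Iterating, $m(R)\le CR^{-\sigma}$ for some $\sigma=\sigma(n,\theta)\in(0,1)$. Lemma \ref{lem:WH} now gives
\begin{equation}\label{eq:vol}
\big|\{x\in\R^n_+:|x|^2+u(x)^2<R^2\}\big|=\int_{M\cap\bB_R}\nu_{n+1}\le CR^{n-\sigma}.
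\end{equation}

\textbf{Step 2. Growth of $u$.} The density estimate for the subgraph gives $|\{u>-r\}\cap B_r^+|\ge cr^n$. Define $R$ by $CR^{n-\sigma}=cr^n/2$. Then $R=c'r^{1+\delta}$ with $\delta=\sigma/(n-\sigma)$, and $R>2r$ for large $r$. By \eqref{eq:vol}, some $x\in B_r^+$ has $u(x)>-r$ and $|x|^2+u(x)^2\ge R^2$. Hence $u(x)\ge R/2$. The same argument for the supergraph gives a point of $B_r^+$ with $u\le-R/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Replacing $u$ by $-u$ and adding dummy variables, we may assume $\theta<\frac\pi2$ and $n=8$. Let $F$ be given by Theorem \ref{thm:grad}.

By \eqref{eq:grad}, in each half-ball the indicator function of $F$ is monotone in all directions close to $e_9$. So $M$ is the graph of a locally Lipschitz function $u$ on a non-empty, relatively open set $\Omega\subset\overline{\R^8_+}$, and
\[
|Du|\le C\big(1+|x|+|u|^{1/3}\big)^2 .
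\]
Along any segment in $\Omega$ starting from a fixed point, this inequality gives $|u|\le C(1+|x|)^3$. Since $M$ is closed, the segment cannot leave $\Omega$. Hence $\Omega=\overline{\R^8_+}$ and $|Du|\le C(1+|x|^2)$.

In the interior, $u$ is a locally Lipschitz weak solution of the minimal surface equation, so it is smooth. At a wall point of $M$, every blow-up is a monotone minimizing cone with $\nu_9\ge c>0$. It is a half-plane by (M2), so the point is regular by (M1). Thus $u\in C^\infty(\overline{\R^8_+})$, and $u$ solves \eqref{eq:main}. It is not affine, because rescalings of its graph converge to the non-flat cylinder $\bC\times\R$.
\end{proof}

\end{document}
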